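\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dev}{\operatorname{dev}}

\begin{document}

\title{Point Location Among Algebraic Hypersurfaces in High Dimensions,\\ with Applications to Fr\'echet Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a set of $n$ real polynomials in $d$ variables of degree at most $\Delta$, and let $D=\binom{d+\Delta}{d}$ be the number of coefficients of each. We present a data structure of size $n^d(D\log n)^{O(d)}$ that identifies the sign vector of $F$ at any query point in $O(D^{2.38}\log n)$ worst-case time. The exponent of $n$ matches that of the number of sign vectors. For constant degree, the query time is polynomial in $d$. Earlier structures either have a query time at least exponential in $d$, or linearize the polynomials and have $D$ in the exponent of their size bound. Even for hyperplanes, our query time improves on the previous $O(d^3\log n)$. As an application, one structure of size $(mn)^{O(dk)}$ on $n$ curves of $m$ vertices in $\real^d$ answers exact range, nearest neighbor, and distance queries under the Fr\'echet distance for $k$-vertex curves in $(dk)^{O(1)}\log(mn)$ time.
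\end{abstract}

\section{Introduction.}

Point location in an arrangement is a general way to answer geometric queries exactly. A query object with $d$ real parameters is viewed as a point in $\real^d$, and the answer is determined by the signs of some polynomials at that point. Cheng and Huang~\cite{CH} used this approach to obtain exact data structures for polygonal curves under the Fr\'echet distance.

Let $F$ be a set of $n\geq2$ real polynomials in $d$ variables. The \emph{sign vector} of $x\in\real^d$ is $(\operatorname{sign}p(x))_{p\in F}\in\{-1,0,1\}^n$. A \emph{point location structure} keeps one record for every realizable sign vector, and given $x$, it returns a pointer to the record of the sign vector of $x$. An application stores its precomputed answers in the records. Different connected cells with the same sign vector are not distinguished. We use $D$ to denote the number of monomials from which the polynomials are formed; for degree $\Delta$ one can take $D=\binom{d+\Delta}{d}$. We work in the real RAM model with the four arithmetic operations and comparisons. We make no assumption on general position or on the sizes of the coefficients.

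For constant degree there are $O(n)^d$ sign vectors, and one polynomial can be evaluated in $d^{O(1)}$ time. One therefore hopes for about $n^d$ space and $d^{O(1)}\log n$ query time. The dependence on $d$ matters whenever the query is a complex object such as a curve. To our knowledge, even $n^{O(d)}$ space has been combined with such a query time only for hyperplanes, and for families such as spheres that become hyperplanes in $O(d)$ dimensions. This paper achieves both goals for arbitrary polynomials of constant degree.

\subsection{Previous work.}

\noindent{\bf Hyperplanes.} For fixed $d$, Clarkson~\cite{Cl} obtained $O(\log n)$ query time with $O(n^{d+\epsilon})$ space, and Chazelle~\cite{Ch} reduced the space to $O(n^d)$. Building on work of Meyer auf der Heide~\cite{MadH}, Meiser~\cite{Me} made the query time polynomial in $d$. Ezra et al.~\cite{EHKS} showed that Meiser's method gives $O(d^4\log n)$ query time with $n^{2d\log d+O(d)}$ space, and they obtained $O(d^3\log n)$ query time with more space. Liu~\cite{Liu} combined a query time polynomial in $d$ and $\log n$ with $d^{O(d^3)}n^d$ space.

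\medskip
\noindent{\bf Algebraic hypersurfaces.} For fixed $d\geq4$ and constant degree, vertical decomposition gives $O(\log n)$ query time with $O(n^{2d-4+\epsilon})$ space~\cite{CEGS,Kol}. Agarwal et al.~\cite{AAEZ} used polynomial partitioning to answer point enclosure queries in $O(\log n)$ time with $O(n^{d+\epsilon})$ space. These query times hide factors that are at least exponential in $d$. The alternative is to replace each monomial by a new variable and use a structure for hyperplanes. The space bound then has $D$ in its exponent, so it is $n^{\Omega(d^2)}$ already for quadrics.

\medskip
\noindent{\bf Decision trees.} More is known if only sign tests are counted and space is free. For hyperplanes, Kane et al.~\cite{KLM} showed that $d^{O(1)}\log n$ \emph{generalized comparisons} suffice, each testing a linear combination of two input forms. Hopkins et al.~\cite{HKLM} obtained randomized linear decision trees of nearly optimal depth. For polynomials, Grigoriev~\cite{Gr} showed that the number of tests can be logarithmic in the number of sign vectors, but one test may involve the product of up to $n$ input polynomials.

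\medskip
\noindent{\bf Fr\'echet queries.} For $n$ curves of $m$ vertices in $\real^d$ and query curves of $k\leq m$ vertices, Cheng and Huang~\cite{CH} achieved $(dk)^{O(1)}\log(mn)$ query time. They chose linearization in order to avoid a query time exponential in $dk$. Their space is $(mn)^{O(d^4k^2\log(dk))}$ for range searching, $(mn)^{\mathrm{poly}(d,k)}$ for nearest neighbor search, and $m^{\mathrm{poly}(d,k)}$ for a distance oracle.

\subsection{Our results.}

\emph{Point location.} We obtain $n^d(D\log n)^{O(d)}$ space and $O(D^{2.38}\log n)$ query time (Theorem~\ref{thm:main}). All constants in our asymptotic notation are absolute, except that they depend on the degree where we assume it to be constant. Only the preprocessing is randomized. For constant degree, the space is $n^{O(d)}$ for all $n$ and $d$. If $d$ is also fixed, it is $n^d\log^{O(1)}n$, which improves on the $O(n^{d+\epsilon})$ bound in~\cite{AAEZ}. For hyperplanes, we get $n^d(d\log n)^{O(d)}$ space and $O(d^{2.38}\log n)$ query time.

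\medskip
\emph{Flats.} The exact nearest neighbor of a point among $n$ flats of arbitrary dimensions in $\real^d$ can be found in $O(d^{4.76}\log n)$ time using $n^{O(d)}$ space.

\medskip
\emph{Fr\'echet queries.} We reduce the exponents of all three space bounds in~\cite{CH} to $O(dk)$, and keep the query time $(dk)^{O(1)}\log(mn)$. For range counting, the exponent of $n$ is $dk+1$, the number of parameters of a query.

\medskip
The main idea is to describe a query by the relative sizes of the terms in the linear relations among the polynomials (Section~\ref{sec:matrix}). Progress on this description can be made with tests drawn from small lists that are fixed in advance. The number of outcomes of such tests is governed by $d$ and not by $D$, which gives a search tree of size $n^{O(d)}$ (Section~\ref{sec:tree}). We then prove that only about $n^d$ descriptions are substantially different. This lets us merge search paths and reach the exponent $d$ (Section~\ref{sec:merge}).

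Several ingredients are borrowed. The recursion on random samples follows~\cite{Cl,Me}. Our ratio tests are the generalized comparisons of~\cite{KLM}, and our good bases are barycentric spanners~\cite{AK}. The projection in Lemma~\ref{lem:basis} is the one used in affine scaling~\cite{Di}. Lemma~\ref{lem:pack} uses the known device of taking entrywise powers to obtain a perturbed identity matrix; see~\cite{Al}.

\section{Background results.}

We need the following results on sign vectors, random sampling, and bases.

\begin{theorem}[{\cite[Chapters 7, 10, and 13]{BPR}}]\label{thm:bpr}
A set of $s\geq2$ real polynomials in $d$ variables of degree at most $t$ has $(st)^{O(d)}$ sign vectors. They can be listed in $(st)^{O(d)}$ time, each with a sample point in an exact algebraic representation. The sign of another polynomial of degree at most $t$ at a sample point can be found within the same time bound.
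\end{theorem}

In particular, emptiness and containment of sets described by sign conditions on these polynomials can be decided in $(st)^{O(d)}$ time.

\begin{theorem}[\cite{BEHW,HW}]\label{thm:net}
Let $\mathcal K$ be a family of subsets of a finite set $S$ that induces at most $\Pi(j)$ subsets on any $j$ elements. Draw $q\geq8/\beta$ elements of $S$ uniformly and independently. The probability that some $K\in\mathcal K$ with $|K|>\beta|S|$ contains no drawn element is at most $2\Pi(2q)2^{-\beta q/2}$.
\end{theorem}

\begin{lemma}[\cite{AK}]\label{lem:ak}
A set of $r$ vectors that spans $\real^D$ contains a basis in which all coordinates of all $r$ vectors have absolute value at most $2$. Such a basis can be found with $rD^{O(1)}$ comparisons between constant multiples of absolute values of $D\times D$ determinants, whose columns are given vectors or unit vectors.
\end{lemma}

Two $q\times q$ matrices can be multiplied in $O(q^{2.376})$ time~\cite{CW}. By block recursion, a positive definite matrix can be inverted within the same bound~\cite{St}.

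\section{Describing a query by a matrix.}\label{sec:matrix}

Suppose that the polynomials in $F$ are linear combinations of $D\geq\max\{d,2\}$ given monomials, each of degree at most $D$. This covers the case $D=\binom{d+\Delta}{d}$. We assume that $n\geq D$ until the end of Section~\ref{sec:merge}. A query starts by evaluating the monomials in $O(D^2)$ time. Afterwards, each polynomial can be evaluated in $O(D)$ time.

\medskip
\noindent{\bf Removing zeros.} Let $u$ be a new variable. Let $G$ consist of the polynomials $p+u$, where $p\in F$, or $-p\in F$, or $p$ is a given monomial, or $p=0$. The members of the last two kinds form a basis $B_0$ of the real vector space $V$ spanned by $G$. From now on we write $D$ for $\dim V$, which increases $D$ by one. Note that $|G|=O(n)$.

For $f\in V$ and $x\in\real^d$, we write $f(x)$ for the value of $f$ at $x$ and $u=\eps$, where $\eps$ is a positive infinitesimal. This value lies in the ordered field $\real(\eps)$. Then $f(x)\neq0$ for all $f\in G$, and the signs of $p(x)+\eps$ and $-p(x)+\eps$ determine the sign of $p(x)$. So it suffices to find the signs of $G$.

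The sign of a polynomial at $(x,\eps)$ is the first nonzero sign at $x$ among the coefficients of $1,u,u^2,\ldots$. Hence Theorem~\ref{thm:bpr} also applies to such signs. Moreover, finitely many inequalities in $\real(\eps)$ remain true if $\eps$ is replaced by a small enough positive real. Hence Lemma~\ref{lem:ak} and the bound on the number of sign vectors also apply to vectors over $\real(\eps)$.

A \emph{ratio test} decides whether $b(x)/a(x)$ is less than, equal to, or greater than a real constant $c$, where $a,b\in G$. It is decided by the signs of $a$ and $b-ca$, and it takes $O(1)$ time once $a(x)$ and $b(x)$ are known.

\medskip
\noindent{\bf The matrix.} A \emph{basis} always means a basis of $V$ contained in $G$. Given a basis $B$, write $f=\sum_{b\in B}\lambda_{f,b}\,b$ for each $f\in G$. The real numbers $\lambda_{f,b}$ do not depend on the query. Define
\[
A^B_{f,b}(x)=\frac{\lambda_{f,b}\,b(x)}{f(x)}.
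\]
Let $A^B_f(x)$ be the row of $f$, and let $A^B_R(x)$ be the matrix with rows $f\in R$. Every row sums to $1$, and $A^B_B(x)$ is the identity. For any bases $B$ and $C$, substituting one expansion into the other gives
\begin{equation}\label{eq:change}
A^C_R(x)=A^B_R(x)\,A^C_B(x).
\end{equation}
We use $\norm{\cdot}$ for the largest $\ell_1$-norm of a row. This is the operator norm induced by $\norm{\cdot}_\infty$, so it is submultiplicative.

Let $R\subseteq G$ span $V$. A basis $B\subseteq R$ is \emph{good} for $R$ at $y$ if all entries of $A^B_R(y)$ have absolute value at most $2$. In that case $\norm{A^B_R(y)}\leq2D$. The row $A^B_f(y)$ lists the coordinates of the vector $f/f(y)$ in the basis $(b/b(y))_{b\in B}$. So Lemma~\ref{lem:ak} finds a good basis at a sample point $y$ with $|R|D^{O(1)}$ sign evaluations of degree $D^{O(1)}$.

A set $U\subseteq\real^d$ is \emph{$\eta$-tight for $R$} if there is a basis $C\subseteq R$ such that $\norm{A^C_R(x)-A^C_R(x')}\leq\eta$ for all $x,x'\in U$. Tightness carries over to any basis in which the matrix is bounded.

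\begin{lemma}\label{lem:change}
Let $U$ be $\eta$-tight for $R$. Let $y\in U$, and let $B\subseteq R$ be a basis with $\norm{A^B_R(y)}\leq K$, where $K\eta\leq1/2$. Then $\norm{A^B_R(x)-A^B_R(y)}\leq4K^2\eta$ for all $x\in U$.
\end{lemma}
\begin{proof}
Let $C$ witness the tightness, and put $M_x=A^C_B(x)$. By \eqref{eq:change}, $M_x^{-1}=A^B_C(x)$. Thus $\norm{M_y^{-1}}\leq K$ and $\norm{M_x-M_y}\leq\eta$. The identity $M_x^{-1}=M_y^{-1}-M_y^{-1}(M_x-M_y)M_x^{-1}$ gives $\norm{M_x^{-1}}\leq2K$. By \eqref{eq:change} again,
\[
A^B_R(x)-A^B_R(y)=\bigl(A^C_R(x)-A^C_R(y)-A^B_R(y)(M_x-M_y)\bigr)M_x^{-1}.
\]
Its norm is at most $(1+K)\eta\cdot2K\leq4K^2\eta$, as $K\geq1$.
\end{proof}

Fix a basis $B$ and a reference point $y$. The \emph{pivot} of $f$ is the element $a\in B$ that maximizes $|A^B_{f,a}(y)|$, with ties broken by a fixed order on $G$. Since the row sums to $1$, we have $|A^B_{f,a}(y)|\geq1/D$. Define the vector $t_f(x)$ by
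\[
t_{f,b}(x)=\frac{A^B_{f,b}(x)}{A^B_{f,a}(x)}=\frac{\lambda_{f,b}}{\lambda_{f,a}}\cdot\frac{b(x)}{a(x)},\qquad b\in B.
\]
Then $\norm{t_f(y)}_\infty\leq1$. The vector $t_f(x)$ can be estimated by ratio tests within $B$, without evaluating $f$. The next lemma shows that this also estimates the row of $f$, provided that the row is bounded at $y$.

\begin{lemma}\label{lem:row}
Let $a$ be the pivot of $f$, and suppose that $|A^B_{f,a}(y)|\leq K$, where $K\geq1$. Let $U$ be a set on which $\norm{t_f(x)-t_f(y)}_\infty\leq1/(2KD)$. Then $f(x)/a(x)$ has a constant sign on $U$, and for all $x,x'\in U$,
\[
\norm{A^B_f(x)}\leq4KD,\qquad \norm{A^B_f(x)-A^B_f(x')}\leq10K^2D^2\norm{t_f(x)-t_f(x')}_\infty.
\]
\end{lemma}
\begin{proof}
Let $s(x)=\sum_bt_{f,b}(x)=f(x)/(\lambda_{f,a}a(x))$, so that $A^B_f=t_f/s$. We have $|s(y)|\geq1/K$, and $|s(x)-s(y)|\leq1/(2K)$ on $U$. Hence $s$ has a constant sign and $|s|\geq1/(2K)$ on $U$. Also $\norm{t_f(x)}_1\leq2D$, which gives the first bound. Let $\theta=\norm{t_f(x)-t_f(x')}_\infty$. The difference of the two rows is
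\[
\frac{t_f(x)-t_f(x')}{s(x)}+t_f(x')\,\frac{s(x')-s(x)}{s(x)s(x')},
\]
and its norm is at most $2KD\theta+8K^2D^2\theta$.
\end{proof}

Given a positive integer $M$, the \emph{$M$-thresholds} of $f$ for a pair $(a,b)\in B^2$ with $\lambda_{f,a}\lambda_{f,b}\neq0$ are the numbers $(j/M)\lambda_{f,a}/\lambda_{f,b}$ for the integers $j\in[-M,M]$. Comparing $b(x)/a(x)$ with them amounts to comparing $\lambda_{f,b}b(x)/(\lambda_{f,a}a(x))$ with the numbers $j/M$. We say that a set $U$ \emph{resolves} $f$ if, for every pair, each of these comparisons has a constant outcome on $U$. In that case, for any reference point $y\in U$,
\begin{equation}\label{eq:resolve}
\norm{t_f(x)-t_f(x')}_\infty\leq1/M\qquad\text{for all }x,x'\in U.
\end{equation}

\section{A search tree with exponent $O(d)$.}\label{sec:tree}

We first consider a small set $Q$ of polynomials. It would be easy to compute a good basis for $Q$ at query time. However, there may be $\binom{|Q|}{D}$ bases, and we cannot afford a subtree for each. We use a rounded projection matrix to select one of only $D^{O(d)}$ bases.

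\begin{lemma}\label{lem:basis}
Let $Q\subseteq G$ be a spanning set of size $q=D^{O(1)}$. In $D^{O(d)}$ time and space, we can partition $\real^d$ into $D^{O(d)}$ classes so that the class of a query can be found in $O(q^{2.376})$ time. Each class is described by $D^{O(1)}$ sign conditions of degree $D^{O(1)}$, and it stores a basis $B\subseteq Q$ such that $\norm{A^B_Q(x)}\leq4D$ throughout the class.
\end{lemma}
\begin{proof}
By \eqref{eq:change}, the column space $W(x)$ of $A^C_Q(x)$ does not depend on the basis $C\subseteq Q$. Let $P(x)$ be the orthogonal projection onto $W(x)$. We first show how to compute its limit $\bar P(x)$ as $\eps\to0$.

Evaluate $Q$ and find $Z=\{f\in Q:f(x)=\eps\}$. By Theorem~\ref{thm:bpr}, there are $D^{O(d)}$ possible sets $Z$. We keep them in a trie. With each $Z$ we store a basis $C\subseteq Q$ that contains a maximal independent subset of $Z$, and the coefficients of $Q$ in this basis. If $f\in Z$, the row $A^C_f(x)$ is supported on $C\cap Z$ and its entries are the constants $\lambda_{f,c}$. If $f\notin Z$, then $f(x)$ has a nonzero limit. So $A^C_Q(x)$ has a finite limit $\bar A$. This matrix contains the identity, so $\bar A^T\bar A$ is positive definite and $\bar P(x)=\bar A(\bar A^T\bar A)^{-1}\bar A^T$.

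The entries of $\bar P(x)$ lie in $[-1,1]$. Locate each of them among the multiples of $1/(16Dq)$ by binary search. The class of $x$ is given by $Z$ and these positions, and we look it up in a second trie. The total time is $O(q^{2.376})$. For a fixed $Z$, the entries of $\bar P(x)$ are rational functions of $x$ of degree $D^{O(1)}$. So all comparisons are decided by a fixed list of $D^{O(1)}$ polynomials of degree $D^{O(1)}$. Theorem~\ref{thm:bpr} bounds the number of classes and lists them.

For each class, take a sample point $y$ and store a basis $B$ that is good for $Q$ at $y$. A vector $w\in W(x)$ equals $A^B_Q(x)w_B$, where $w_B$ is its restriction to $B$. Hence $\norm{A^B_Q(x)}$ is the maximum of $\norm w_\infty/\norm{w_B}_\infty$ over the nonzero $w\in W(x)$. Let $x$ be in the class of $y$, so that $\norm{P(x)-P(y)}\leq1/(8D)$. Take $w\in W(x)$ and let $w'=P(y)w\in W(y)$. Then $\norm{w-w'}_\infty\leq\norm w_\infty/(8D)$ and $\norm{w'}_\infty\leq2D\norm{w'_B}_\infty$. Therefore
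\[
\norm w_\infty\leq2D\norm{w_B}_\infty+\frac{2D+1}{8D}\norm w_\infty,
\]
which implies that $\norm w_\infty\leq4D\norm{w_B}_\infty$.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $B$ be a basis, $S\subseteq G$, $\eta\in(0,1)$, and $\Lambda=(|S|+D)/\eta$. In $\Lambda^{O(d)}$ expected time, we can build a tree of size $\Lambda^{O(d)}$ that routes any query to a leaf in $O(D^{2.38}\log\Lambda)$ time. The queries that reach a given leaf form an $\eta$-tight set for $B\cup S$, described by $\Lambda^{O(1)}$ sign conditions of degree $D^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\rho=2D^{0.001}$. We describe a node for the pair $(B,S)$ with $S\neq\emptyset$. Each child will have a list of at most $|S|/\rho$ polynomials.

\emph{The sample.} For a basis $B'$, let $K_{B'}(x)$ be the set of $f\in S$ such that some entry of $A^{B'}_f(x)$ exceeds $4D$ in absolute value. Draw a sample $Q$ of $q=\lceil c\rho D\log D\rceil$ elements of $S$ independently, for a large constant $c$. We claim that with probability at least $1/2$, for all bases $B'\subseteq B\cup Q$ and all $x$,
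\begin{equation}\label{eq:net}
K_{B'}(x)\cap Q=\emptyset\quad\Longrightarrow\quad|K_{B'}(x)|\leq|S|/(2\rho).
\end{equation}
There are at most $(q+D)^D$ ways to specify $B'$ by elements of $B$ and positions in the sample. Fix one, and condition on the draws at these positions. At least $q-D$ independent draws remain. Whether $f\in K_{B'}(x)$ is decided by $D$ quadratic forms in the $D$ values $b(x)$, $b\in B'$. So Theorem~\ref{thm:net} applies with $\Pi(j)=(jD)^{O(D)}$. The total failure probability is at most $(qD)^{O(D)}2^{-(q-D)/(4\rho)}\leq1/2$, as claimed.

\emph{The children.} A query first uses Lemma~\ref{lem:basis} for $B\cup Q$ to obtain a class and its basis $B'$. Let $M=8D^2$. For each pair $(a,b)$ in $B'$, the preprocessing sorts the multiset of $M$-thresholds of all $f\in S$. It selects every $j$-th element as a \emph{breakpoint}, where $j=\lfloor|S|/(2\rho D^2)\rfloor+1$. There are $O(M\rho D^2)$ breakpoints, and each open interval into which they cut the line contains at most $|S|/(2\rho D^2)$ thresholds. The query locates $b(x)/a(x)$ at a breakpoint or in one of these intervals by binary search. The class and the $D^2$ locations determine the child. For each class, the ratio tests come from a list of size $D^{O(1)}$. So there are $D^{O(d)}$ children, and we keep them in a trie.

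Let $U$ be the set of all points in $\real^d$ that this node would send to a particular child. Let $S_U$ consist of those $f\in S$ for which some entry of $A^{B'}_f$ exceeds $16D^2$ in absolute value somewhere on $U$. Take $y\in U$. Since $\norm{A^{B'}_Q(y)}\leq4D$, \eqref{eq:net} gives $|K_{B'}(y)|\leq|S|/(2\rho)$. By the choice of the breakpoints, $U$ resolves all but at most $|S|/(2\rho)$ members of $S$. If $f$ is resolved and $f\notin K_{B'}(y)$, then \eqref{eq:resolve} and Lemma~\ref{lem:row} with $K=4D$ show that $f\notin S_U$. Hence $|S_U|\leq|S|/\rho$. We compute the lists $S_U$ by Theorem~\ref{thm:bpr}, and draw a new sample if one of them is too long. Then we recurse on each pair $(B',S_U)$.

\emph{The last step.} The lists become empty after at most $h=1+\lfloor\log_\rho(|S|+1)\rfloor$ rounds. Let $B^*$ be the last basis on the path of a query $x$. In the first round, the rows of $B\cup(S\setminus S_U)$ in the basis $B'$ have norm at most $16D^3$ at $x$. By \eqref{eq:change} and induction on the number of rounds,
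\[
\norm{A^{B^*}_{B\cup S}(x)}\leq K^*,\qquad\text{where }K^*=(16D^3)^h=\Lambda^{O(1)}.
\]
Let $M^*=\lceil10(K^*D)^2/\eta\rceil$. For each pair $(a,b)$ in $B^*$, the query finally locates $b(x)/a(x)$ among all $M^*$-thresholds of the original set $B\cup S$. These locations determine the leaf. The set of queries that reach a leaf resolves every member of $B\cup S$. It is therefore $\eta$-tight by \eqref{eq:resolve} and Lemma~\ref{lem:row}.

The rounds produce $D^{O(dh)}=\Lambda^{O(d)}$ nodes. The last step uses a list of $\Lambda^{O(1)}$ ratio tests, so it multiplies the size by $\Lambda^{O(d)}$. Each node is built in $\Lambda^{O(d)}$ expected time. A query spends $O(q^{2.376})=O(D^{2.38})$ time per round and $O(D^2\log\Lambda)$ time in the last step.
\end{proof}

\section{Reducing the exponent to $d$.}\label{sec:merge}

We will apply Lemma~\ref{lem:tree} only to lists of size $(D\log n)^{O(1)}$, and merge search paths between consecutive applications. The merged paths meet in sets that we call boxes. Put
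\[
\delta=\frac1{64D^2},\qquad\eta_0=\frac{\delta}{256D^2}.
\]

\subsection{Boxes.}

Let $R\subseteq G$ span $V$, and let $B$ be good for $R$ at $y$. Take pivots with respect to $B$ and $y$. For each $(a,b)\in B^2$, choose a \emph{guard} $g_{ab}$ that maximizes $|\lambda_{f,b}/\lambda_{f,a}|$ among all $f\in R$ with pivot $a$. There is at least one candidate, namely $a$. Define
\[
\dev(x)=\max_{\text{guards }g,\ b\in B}|A^B_{g,b}(x)-A^B_{g,b}(y)|,\qquad
\gamma(x)=\bigl(t_{g_{ab},b}(x)\bigr)_{a,b\in B}.
\]
A polynomial $f\in G$ with pivot $a$ is \emph{controlled} if $|A^B_{f,a}(y)|\leq2$ and $|\lambda_{f,b}/\lambda_{f,a}|\leq|\lambda_{g_{ab},b}/\lambda_{g_{ab},a}|$ for all $b\in B$. Every member of $R$ is controlled. Although there are at most $D^2$ guards, they govern the rows of all controlled polynomials.

\begin{lemma}\label{lem:guard}
Let $U=\{x:\dev(x)\leq4\delta\}$, and let $x,x'\in U$.
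\begin{enumerate}
\item[(i)] $\norm{\gamma(x)-\gamma(y)}_\infty\leq4D\dev(x)\leq1/(4D)$.
\item[(ii)] Let $f$ be controlled, with pivot $a$. Then $f/a$ has a constant sign on $U$, $\norm{A^B_f(x)}\leq8D$, and $\norm{A^B_f(x)-A^B_f(x')}\leq40D^2\norm{\gamma(x)-\gamma(x')}_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=g_{ab}$ and $e=A^B_g(x)-A^B_g(y)$. We have $|A^B_{g,a}(x)|\geq1/D-4\delta\geq1/(2D)$ and
\[
t_{g,b}(x)-t_{g,b}(y)=\frac{e_b-t_{g,b}(y)\,e_a}{A^B_{g,a}(x)}.
\]
This proves (i). If $f$ is controlled and has pivot $a$, then $t_{f,b}$ equals $t_{g_{ab},b}$ times a constant of absolute value at most $1$. So (ii) follows from (i) and Lemma~\ref{lem:row} with $K=2$.
\end{proof}

For each guard $g$ and each $b\in B$, choose a multiple $c_{g,b}$ of $\delta$ within $\delta$ of $A^B_{g,b}(y)$. The \emph{box for $R$ with center $y$} is
\[
\bigl\{x\in\real^d:|A^B_{g,b}(x)-c_{g,b}|\leq3\delta\text{ for all guards }g\text{ and all }b\in B\bigr\}.
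\]
It contains $\{\dev\leq2\delta\}$ and is contained in $\{\dev\leq4\delta\}$. It is described by $O(D^3)$ ratio tests, and these do not involve the coordinates of $y$.

\subsection{Counting boxes.}

The following packing bound is the source of the exponent $d$.

\begin{lemma}\label{lem:pack}
Let $R\subseteq G$ span $V$. If $y_1,\ldots,y_N\in\real^d$ and no pair $\{y_i,y_j\}$ with $i\neq j$ is $\eta_0$-tight for $R$, then $N\leq n^d(D\log n)^{O(d)}$.
\end{lemma}
\begin{proof}
For a subset $B\subseteq R$ of size $D$, let $\det B$ be its determinant in the coordinates given by $B_0$. Define
\[
p_B(x)=|\det B|\prod_{f\in R\setminus B}f(x),\qquad\Psi(x)=\max_B|p_B(x)|>0.
\]
We regard $p_B$ as a polynomial in $x$ over $\real(\eps)$. Its degree is at most $|R|D$. If $B$ is a basis, $b\in B$, and $f\in R\setminus B$, Cramer's rule gives $p_BA^B_{f,b}=\pm p_{(B\setminus\{b\})\cup\{f\}}$. If $f\in B$, then $A^B_{f,b}$ is $0$ or $1$. In both cases,
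\begin{equation}\label{eq:cramer}
p_BA^B_{f,b}\text{ is a polynomial of degree at most }|R|D,\quad\text{and}\quad|p_BA^B_{f,b}|\leq\Psi.
\end{equation}

Fix $i$ and choose $B$ with $|p_B(y_i)|=\Psi(y_i)$. By \eqref{eq:cramer}, the entries of $A^B_R(y_i)$ have absolute value at most $1$, so $B$ is good. Take the guards and the function $\dev$ for $B$ and $y_i$. Let $\theta=\eta_0/(160D^3)$. If $\dev(y_j)\leq\theta$, Lemma~\ref{lem:guard} gives $\norm{A^B_R(y_j)-A^B_R(y_i)}\leq\eta_0$. Hence $\dev(y_j)>\theta$ for all $j\neq i$. Define
\[
H_i(x)=p_B(x)^2\Bigl(1-\frac1{8D^3}\sum_{\text{guards }g,\ b\in B}\bigl(A^B_{g,b}(x)-A^B_{g,b}(y_i)\bigr)^2\Bigr).
\]
By \eqref{eq:cramer}, $H_i$ is a polynomial of degree at most $2|R|D$. The sum has at most $D^3$ terms, and each term times $p_B^2$ is at most $4\Psi^2$. So $H_i\geq-\Psi^2/2$ everywhere. For $j\neq i$, the factor in parentheses is at most $1-\zeta$ at $y_j$, where $\zeta=\theta^2/(8D^3)$. Consequently,
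\[
H_i(y_i)=\Psi(y_i)^2,\qquad|H_i(y_j)|\leq(1-\zeta)\Psi(y_j)^2\quad\text{for }j\neq i.
\]

Let $\ell=\lceil\zeta^{-1}\ln N\rceil$. The matrix $\bigl(H_i(y_j)^\ell/\Psi(y_j)^{2\ell}\bigr)_{i,j}$ has ones on the diagonal and entries of absolute value at most $1/N$ elsewhere. It is strictly diagonally dominant, and hence nonsingular. So $H_1^\ell,\ldots,H_N^\ell$ are linearly independent over $\real(\eps)$. They are polynomials in $d$ variables of degree at most $2\ell|R|D$, which gives
\[
N\leq\binom{2\ell|R|D+d}{d}\leq\bigl(e\,(2\ell|R|D/d+1)\bigr)^d.
\]
Let $\nu=N^{1/d}$. Then $\ell/d\leq\zeta^{-1}\ln\nu+1$. Since $\zeta^{-1}=D^{O(1)}$ and $|R|=O(n)$, we get $\nu\leq nD^{O(1)}(1+\ln\nu)$. It follows that $\nu\leq nD^{O(1)}\log n$.
\end{proof}

Given a finite family of nonempty $\eta_0$-tight sets for $R$, we \emph{merge} them as follows. Examine the sets one by one. If the current set $U$ is contained in an existing box, assign it to that box. Otherwise, pick $y\in U$ and a good basis for $R$ at $y$, create the box with center $y$, and assign $U$ to it.

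\begin{lemma}\label{lem:merge}
Every set is contained in its assigned box, and at most $n^d(D\log n)^{O(d)}$ boxes are created.
\end{lemma}
\begin{proof}
Consider a box with center $y$ and basis $B$. Suppose that an $\eta_0$-tight set $U$ contains a point $z$ with $\dev(z)\leq\delta$. Lemma~\ref{lem:guard} gives $\norm{A^B_R(z)}\leq8D$. By Lemma~\ref{lem:change}, $\norm{A^B_R(x)-A^B_R(z)}\leq256D^2\eta_0=\delta$ for all $x\in U$. So $\dev\leq2\delta$ on $U$, and the box contains $U$. Taking $z=y$ proves the first assertion.

Now let $z\in U$ be the center of a later box. If $\{y,z\}$ were $\eta_0$-tight, Lemma~\ref{lem:change} would give $\dev(z)\leq16D^2\eta_0\leq\delta$. The earlier box would then contain $U$, and the later box would not have been created. So Lemma~\ref{lem:pack} applies to the centers.
\end{proof}

\subsection{The data structure.}

\noindent{\bf Levels.} Let $\kappa=D\log_2n$ and $L=\lceil\log_\kappa(4|G|)\rceil$. Set $R_L=G$. For $i=L-1,\ldots,0$, obtain $R_i$ from $R_{i+1}$ by keeping $B_0$ and keeping every other element independently with probability $1/\kappa$. With probability at least $3/4$, we have $R_0=B_0$.

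Level $i$ of the structure is a collection of boxes for $R_i$. The \emph{conflict list} of such a box consists of the members of $R_{i+1}$ that are not controlled. We claim that with probability at least $3/4$, every possible box at every level has a conflict list of size $O(\kappa D^2\log n)=\kappa^{O(1)}$.

To see this, let $K$ be the set of uncontrolled members of $G$. It is determined by the basis $B$, the guards, and the signs at the center $y$ of
\[
(\lambda_{f,b}b)^2-(\lambda_{f,a}a)^2\quad\text{and}\quad(\lambda_{f,a}a)^2-4f^2,\qquad f\in G,\ a,b\in B.
\]
These are quadratic forms in the $D$ values $b(y)$. So $K$ belongs to a family of $|G|^{D+D^2}(nD)^{O(D)}=n^{O(D^2)}$ sets, and this family does not depend on the random choices. Moreover, $K\cap R_i=\emptyset$. For a fixed set $K$, the probability that $|K\cap R_{i+1}|\geq s$ and $K\cap R_i=\emptyset$ is at most $e^{-s/\kappa}$. A union bound proves the claim. We restart the construction if $R_0\neq B_0$ or if we meet a conflict list that is too long. The expected number of attempts is at most two.

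\medskip
\noindent{\bf From one level to the next.} The set $\real^d$ is tight for $B_0$, so level $0$ is a single box equal to $\real^d$. Consider a box at level $i<L$ with basis $B$ and conflict list $S$. Let $\eta_1=\eta_0/(400D^3)$. A query $x$ in this box performs two steps.
\begin{enumerate}
\item Locate every coordinate of $\gamma(x)$ among the multiples of $\eta_1$ in $[-2,2]$. This takes $O(D^2\log D)$ ratio tests from a list of size $D^{O(1)}$, so there are $D^{O(d)}$ outcomes.
\item Descend the tree of Lemma~\ref{lem:tree} for $B$, $S$, and $\eta_1$. We keep one copy of this tree for each outcome of the first step.
\end{enumerate}
A \emph{piece} is a nonempty set consisting of all points of the box that have given outcomes in both steps. There are $\kappa^{O(d)}$ pieces per box. Each is described by $\kappa^{O(1)}$ sign conditions of degree $D^{O(1)}$.

\begin{lemma}\label{lem:piece}
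Every piece is $\eta_0$-tight for $R_{i+1}$.
\end{lemma}
\begin{proof}
Let $U$ be a piece and let $T=B\cup S$. Choose a basis $C$ that is good for $T$ at some point of $U$. Since $U$ is $\eta_1$-tight for $T$, Lemma~\ref{lem:change} shows that for all $x,x'\in U$,
\[
\norm{A^C_T(x)-A^C_T(x')}\leq32D^2\eta_1,\qquad\norm{A^C_T(x)}\leq3D.
\]
Every $f\in R_{i+1}\setminus T$ is controlled. By the first step and Lemma~\ref{lem:guard}, $\norm{A^B_f(x)}\leq8D$ and $\norm{A^B_f(x)-A^B_f(x')}\leq40D^2\eta_1$. As $A^C_f=A^B_fA^C_B$ and $B\subseteq T$, we obtain
\[
\norm{A^C_f(x)-A^C_f(x')}\leq40D^2\eta_1\cdot3D+8D\cdot32D^2\eta_1\leq\eta_0.
\]
Thus $C$ witnesses the tightness.
\end{proof}

We merge the pieces of all boxes at level $i$ to obtain the boxes at level $i+1$. Each piece stores a pointer to its assigned box. By Lemmas~\ref{lem:merge} and~\ref{lem:piece}, a query lies in every box that it visits.

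\medskip
\noindent{\bf The answer.} In a box at level $L$, every member of $G$ is controlled. By Lemma~\ref{lem:guard}, the signs of the $D$ members of its basis determine the signs of all of $G$. The query looks up these $D$ signs in a trie with $D^{O(d)}$ leaves. During preprocessing, we evaluate $F$ at a sample point for each leaf and link the leaf to the record of that sign vector.

\medskip
\noindent{\bf Analysis.} Each level has $n^d\kappa^{O(d)}$ boxes, and each box needs $\kappa^{O(d)}$ space. A query spends $O(D^{2.38}\log\kappa)$ time per level, and $L\log\kappa=O(\log n)$. By Theorem~\ref{thm:bpr}, testing whether a piece lies in a box takes $\kappa^{O(d)}$ time. Creating a box with its guards, conflict list, trees, and trie takes $n\kappa^{O(d)}$ expected time. So the expected preprocessing time is $n^{2d}\kappa^{O(d)}$.

If $n<D$, we instead evaluate all of $F$ in $O(D^2)$ time and look up the sign vector in a trie. By Theorem~\ref{thm:bpr}, this takes $D^{O(d)}$ space and preprocessing time in general, and $n^{O(d)}$ for constant degree. We have proved our main result.

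\begin{theorem}\label{thm:main}
Let $F$ be a set of $n\geq2$ polynomials in $d$ variables that are real linear combinations of $D\geq\max\{d,2\}$ given monomials of degree at most $D$. In $n^{2d}(D\log n)^{O(d)}$ expected time, we can build a point location structure for $F$ of size $n^d(D\log n)^{O(d)}$ with worst-case query time $O(D^{2.38}\log n)$. If the degree is constant, the size and the expected preprocessing time are $n^{O(d)}$, and the query time is $d^{O(1)}\log n$.
\end{theorem}

For $n\geq d$, hyperplanes in general position already require at least $\binom nd\geq(n/d)^d$ records. So the size is optimal up to the factor $(D\log n)^{O(d)}$. Fast matrix multiplication is used only in Lemma~\ref{lem:basis}. Without it, the query time is $O(D^{3.01}\log n)$.

\section{Applications.}

\subsection{Semialgebraic sets and flats.}

Consider $n$ semialgebraic sets, each defined by $O(1)$ polynomials of constant degree. The sign vector of all these polynomials determines which sets contain the query point, so we can store their number in the record. Next, consider $n$ flats. The squared distance from $x$ to a flat is a polynomial in $x$ of degree at most two. The signs of the pairwise differences of these polynomials determine a nearest flat, and here $D=O(d^2)$.

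\begin{theorem}
Given $n\geq2$ semialgebraic sets in $\real^d$ as above, we can count those that contain a query point in $d^{O(1)}\log n$ time using $n^d(d\log n)^{O(d)}$ space. Given $n\geq2$ flats of arbitrary dimensions in $\real^d$, we can find one nearest to a query point in $O(d^{4.76}\log n)$ time using $n^{O(d)}$ space.
\end{theorem}

\subsection{Fr\'echet range counting.}

Let $\mathcal T$ be a set of $n$ polygonal curves of $m$ vertices in $\real^d$, and let $\sigma$ be a query curve of $k$ vertices, where $2\leq k\leq m$. We assume that consecutive vertices of a curve are distinct. The Fr\'echet distance $d_F(\sigma,\tau)$ is the least $r$ such that two points can traverse $\sigma$ and $\tau$ continuously and monotonically while staying within distance $r$. The weak Fr\'echet distance drops the monotonicity.

We use a version of the polynomial encoding in~\cite{CH}. We derive it here because we need it to be affine in $z=r^2$. Take an edge $vv'$ of one of the two curves and a vertex $p$ of the other. Let
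\[
\ell=\norm{v'-v}_2^2,\qquad s_p=\langle p-v,v'-v\rangle,\qquad h_p=(z-\norm{p-v}_2^2)\,\ell+s_p^2.
\]
For $t\in[0,\ell]$, the point $v+(t/\ell)(v'-v)$ is within distance $r$ of $p$ if and only if $(t-s_p)^2\leq h_p$. The decision procedures of Alt and Godau~\cite{AG}, for both distances, need only the following information for each edge: which $h_p$ are nonnegative, and the order, including ties, of $0$, $\ell$, and the corresponding numbers $s_p\pm\sqrt{h_p}$. Squaring at most twice shows that this information is determined by the signs of
\begin{gather*}
h_p,\quad s_p,\quad s_p-\ell,\quad s_p^2-h_p,\quad(s_p-\ell)^2-h_p,\\
g,\quad h_p-h_q,\quad g^2-h_p-h_q,\quad g^4-2g^2(h_p+h_q)+(h_p-h_q)^2,
\end{gather*}
where $p$ and $q$ range over the vertices of the other curve and $g=s_p-s_q$. The last polynomial equals $(g^2-h_p-h_q)^2-4h_ph_q$.

Let $\mathcal P$ consist of $z$ and these polynomials for all edges and all $\tau\in\mathcal T$. It has $O(nkm^2)$ members. They have degree at most $8$ in $dk+1$ variables, namely $z$ and the coordinates of $\sigma$. Since $h_p-h_q$ does not involve $z$, each is affine in $z$. We apply Theorem~\ref{thm:main} to $\mathcal P$ and store a count in each record.

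\begin{theorem}
For $n\geq2$, there is a structure of size $n^{dk+1}(dm\log n)^{O(dk)}$ that, given $\sigma$ and $r\geq0$, counts the curves in $\mathcal T$ within Fr\'echet distance $r$ of $\sigma$ in $(dk)^{O(1)}\log(mn)$ time. The same holds for the weak Fr\'echet distance.
\end{theorem}

\subsection{Range reporting, nearest neighbors, and distance oracles.}

Write the members of $\mathcal P$ as $\alpha_i(\sigma)-\beta_i(\sigma)z$. Whenever $\beta_j(\sigma)\neq0$, call $z_j=\alpha_j(\sigma)/\beta_j(\sigma)$ a \emph{candidate}. Zero is a candidate because $z\in\mathcal P$. Every value $d_F(\sigma,\tau)^2$ is a candidate too. Otherwise, we could decrease $z$ slightly from that value without changing any sign, and the decision procedure would still accept.

Let $F$ consist of all $\beta_i$ and all $\alpha_i\beta_j-\alpha_j\beta_i$. These are $(mn)^{O(1)}$ polynomials of constant degree in $dk$ variables. Their signs at $\sigma$ determine which candidates exist and how they are ordered. They also determine the sign vector of $\mathcal P$ at each candidate, since $\alpha_i-\beta_iz_j=(\alpha_i\beta_j-\alpha_j\beta_i)/\beta_j$. So for each $\tau\in\mathcal T$, they determine an index $j$ of the smallest nonnegative candidate that the decision procedure accepts. For this index, $z_j=d_F(\sigma,\tau)^2$.

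We apply Theorem~\ref{thm:main} to $F$. Each record stores these $n$ indices and the curves sorted by their distance from $\sigma$. A candidate involves $O(1)$ vertices, so any squared distance can be evaluated in $O(d)$ time. A range query is answered by a binary search in the sorted list.

For queries on a subcurve of positive length of a curve $\tau$, we proceed as in~\cite{CH}. We build one structure for each choice of the first and last edges of the subcurve, and use two more variables for the positions of its endpoints on these edges. The polynomials still have constant degree and are still affine in $z$.

\begin{theorem}
In $(mn)^{O(dk)}$ expected time, we can build a structure of size $(mn)^{O(dk)}$ that answers each of the following queries for a $k$-vertex curve $\sigma$ in $(dk)^{O(1)}\log(mn)$ time plus the output size:
\begin{enumerate}
\item[(i)] given $r$, report the curves in $\mathcal T$ within Fr\'echet distance $r$ of $\sigma$;
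\item[(ii)] given $j$, return the $j$-th nearest neighbor of $\sigma$ in $\mathcal T$;
\item[(iii)] given $\tau\in\mathcal T$ and a subcurve $\tau'\subseteq\tau$ of positive length, return $d_F(\sigma,\tau')^2$.
\end{enumerate}
The same holds for the weak Fr\'echet distance.
\end{theorem}

\section{Conclusion.}

Point location among algebraic hypersurfaces can be done with a space exponent equal to the number of variables, and with a query time that is logarithmic in $n$ and polynomial in the number of monomials. Several questions remain. The constant in the exponent of $(D\log n)^{O(d)}$ is large, and our preprocessing time is roughly the square of the size. We also do not know whether $D$ in the query time can be replaced by the size of an arithmetic circuit for one input polynomial. This is related to the question, surveyed by Koiran~\cite{Koi}, of which problems over the reals have computation trees of polynomial depth.

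\begin{thebibliography}{99}\small
\bibitem{AAEZ} P.~K. Agarwal, B.~Aronov, E.~Ezra, and J.~Zahl. Efficient algorithm for generalized polynomial partitioning and its applications. \emph{SIAM J. Comput.}, 50, 2021.
\bibitem{Al} N.~Alon. Perturbed identity matrices have high rank: proof and applications. \emph{Combin. Probab. Comput.}, 18, 2009.
\bibitem{AG} H.~Alt and M.~Godau. Computing the Fr\'echet distance between two polygonal curves. \emph{Internat. J. Comput. Geom. Appl.}, 5, 1995.
\bibitem{AK} B.~Awerbuch and R.~Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. System Sci.}, 74, 2008.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
\bibitem{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM}, 36, 1989.
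\bibitem{Ch} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.}, 9, 1993.
\bibitem{CEGS} B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir. A singly exponential stratification scheme for real semi-algebraic varieties and its applications. \emph{Theoret. Comput. Sci.}, 84, 1991.
\bibitem{CH} S.-W. Cheng and H.~Huang. Solving Fr\'echet distance problems by algebraic geometric methods. In \emph{Proc. SODA}, 2024.
\bibitem{Cl} K.~L. Clarkson. New applications of random sampling in computational geometry. \emph{Discrete Comput. Geom.}, 2, 1987.
\bibitem{CW} D.~Coppersmith and S.~Winograd. Matrix multiplication via arithmetic progressions. \emph{J. Symbolic Comput.}, 9, 1990.
\bibitem{Di} I.~I. Dikin. Iterative solution of problems of linear and quadratic programming. \emph{Soviet Math. Dokl.}, 8, 1967.
\bibitem{EHKS} E.~Ezra, S.~Har-Peled, H.~Kaplan, and M.~Sharir. Decomposing arrangements of hyperplanes: VC-dimension, combinatorial dimension, and point location. \emph{Discrete Comput. Geom.}, 64, 2020.
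\bibitem{Gr} D.~Grigoriev. Topological complexity of the range searching. \emph{J. Complexity}, 16, 2000.
\bibitem{HW} D.~Haussler and E.~Welzl. $\epsilon$-nets and simplex range queries. \emph{Discrete Comput. Geom.}, 2, 1987.
\bibitem{HKLM} M.~Hopkins, D.~M. Kane, S.~Lovett, and G.~Mahajan. Point location and active learning: learning halfspaces almost optimally. In \emph{Proc. FOCS}, 2020.
\bibitem{KLM} D.~M. Kane, S.~Lovett, and S.~Moran. Generalized comparison trees for point-location problems. In \emph{Proc. ICALP}, 2018.
\bibitem{Koi} P.~Koiran. Circuits versus trees in algebraic complexity. In \emph{Proc. STACS}, 2000.
\bibitem{Kol} V.~Koltun. Almost tight upper bounds for vertical decompositions in four dimensions. \emph{J. ACM}, 51, 2004.
\bibitem{Liu} D.~Liu. A note on point location in arrangements of hyperplanes. \emph{Inform. Process. Lett.}, 90, 2004.
\bibitem{Me} S.~Meiser. Point location in arrangements of hyperplanes. \emph{Inform. and Comput.}, 106, 1993.
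\bibitem{MadH} F.~Meyer auf der Heide. A polynomial linear search algorithm for the $n$-dimensional knapsack problem. \emph{J. ACM}, 31, 1984.
\bibitem{St} V.~Strassen. Gaussian elimination is not optimal. \emph{Numer. Math.}, 13, 1969.
\end{thebibliography}

\end{document}
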